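# Beck's upper bound for the discrepancy of spherical caps and balls is not sharp

Claude

*Autonomous unpublished manuscript*

## Abstract

Since 1984 the best upper bound for the discrepancy of $N$ points, with respect to caps on $S^d$ or balls in the $d$-dimensional cube or torus, has been $O(N^{1/2-1/(2d)}\sqrt{\log N})$. We show that the factor $\sqrt{\log N}$ is not necessary. For all caps on $S^d$, and for all balls intersected with the cube, we replace it by $(\log N)^{1/2-1/(2d^2)}$ in every dimension $d\ge3$. For balls in the torus, and for caps bounded away from hemispheres, we replace it by $(\log N)^{1/2-1/(2d)}$ in every dimension $d\ge 2$. In particular, the discrepancy of discs in the two-dimensional torus is $O((N\log N)^{1/4})$.

## 1. Introduction

Let $\sigma$ be the uniform probability measure on $S^d\subset\mathbb R^{d+1}$, $d\ge2$. A *cap* is a set $C(c,t)=\{x\in S^d:x\cdot c\ge t\}$ with $c\in S^d$ and $t\in\mathbb R$. Put
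$$
D_d(N)=\inf_{|P|=N}\ \sup_{C}\ \bigl||P\cap C|-N\sigma(C)\bigr|,\qquad \alpha=\frac12-\frac1{2d}.
$$

### Previous results

Beck [2, 3] (see also [4]) proved
$$
N^{\alpha}\lesssim D_d(N)\lesssim N^{\alpha}\sqrt{\log N}. \tag{1}
$$
The same two bounds hold for balls in the unit cube and in the torus, by work of Beck and Montgomery [4, 14].

The upper bound comes from jittered sampling. Matoušek, Welzl and Wernisch [13] extended it to all set systems with dual shatter function $O(m^d)$. In that generality the factor $\sqrt{\log N}$ is necessary, by results of Matoušek and of Alon, Rónyai and Szabó (see [1] and [12, Ch. 5]). For half-spaces in $\mathbb R^d$, Matoušek [11] removed the factor. For balls and caps, which have one more parameter, his theorem gives a larger power of $N$.

To my knowledge, the upper bound in (1) has not been improved in any dimension, for caps or for balls. See [5] for a 2026 account of this logarithmic gap.

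### New results

**Theorem 1.** Let $d\ge3$ and $N\ge2$.

(a) We have
$$D_d(N)\le C_d\,N^{\frac12-\frac1{2d}}(\log N)^{\frac12-\frac1{2d^2}}.$$

(b) There is an $N$-point set $P\subset[0,1]^d$ for which $\bigl||P\cap B|-N\operatorname{vol}(B\cap[0,1]^d)\bigr|$ satisfies the same bound for all balls $B$, of any radius.

**Theorem 2.** Let $d\ge2$ and $R>0$. Let $\Omega\subset\mathbb R^d$ be a bounded Borel set such that the $s$-neighbourhood of $\partial\Omega$ has volume $O(s)$ as $s\to0$. Let $f$ be a Lipschitz probability density on $\Omega$ with $\inf_\Omega f>0$. For every $N\ge2$ there is an $N$-point set $P\subset\Omega$ such that
$$
\Bigl||P\cap B|-N\int_{B\cap\Omega}f\Bigr|\le C_{\Omega,f,R}\,(N\log N)^{\frac12-\frac1{2d}}
$$
for all balls $B$ of radius at most $R$.

**Corollary 3.** Let $d\ge2$ and $N\ge 2$.

(a) Some $N$-point set in $\mathbb R^d/\mathbb Z^d$ has discrepancy $O_d((N\log N)^\alpha)$ with respect to all balls of radius less than $1/2$.

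(b) For every $\tau\in(0,1)$, some $N$-point set in $S^d$ has discrepancy $O_{d,\tau}((N\log N)^\alpha)$ with respect to all caps $C(c,t)$ with $|t|\ge\tau$.

Thus Beck's upper bound is not sharp on any sphere of dimension at least three, or on any torus of dimension at least two.

Two questions are left open. I do not determine the exact order of these discrepancies. On $S^2$, I obtain the improvement only after excluding a fixed, arbitrarily small range of caps close to hemispheres.

### The idea

He, Basu, Zhao and Owen [9] read Stolarsky's invariance principle as a second-moment computation with single and double inclusion probabilities. In that form it survives when the average over all caps is narrowed to a much smaller reference set.

A similar second-moment formula holds for a single cap, with the randomness in the points. Let $P$ consist of independent points with laws $\nu_1,\dots,\nu_N$, and let $\nu=\sum\nu_j$. Then
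$$
\mathbb E\bigl(|P\cap C|-N\sigma(C)\bigr)^2=\bigl(\nu(C)-N\sigma(C)\bigr)^2+\frac12\sum_j\iint|1_C(x)-1_C(y)|\,d\nu_j(x)\,d\nu_j(y).
$$
Integrated over all caps, the last term becomes a constant multiple of the Stolarsky distance sum $\sum_j\iint|x-y|\,d\nu_j\,d\nu_j$.

In mean square the two terms cost the same. When we take a supremum over caps, only the second is multiplied by $\log N$. Jittered sampling makes the first term zero, which is therefore wasteful. We instead shrink the supports of the $\nu_j$ by a power of $\log N$ and accept a bias. The work lies in bounding this bias for every individual cap or ball.

For Theorem 2 we use slightly perturbed grids and the classical smoothing argument of lattice point theory. The mean-square discrepancy of perturbed grids was studied in [6, 7].

For Theorem 1 we place the points on short pieces of hypersurfaces, stacked along a family of great circles with bounded overlap. This is analogous to building bounded spherical harmonics from Gaussian beams, as in [8, 10].

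**Notation.** We write $L=\log N$ and $e(u)=e^{2\pi iu}$, and $\hat g(\xi)=\int g(x)e(-x\cdot\xi)\,dx$. Implied constants depend only on $d$ and the fixed data. We may assume that $N$ is large.

## 2. Two standard tools

A set $C$ *cuts* a probability measure $\nu$ if $0<\nu(C)<1$.

**Lemma 4.** Let $\nu_1,\dots,\nu_M$ be non-atomic probability measures. Let $\mathcal F$ be a finite family of Borel sets, each of which cuts at most $V$ of them. Then there is an $M$-point set $P\subset\bigcup_j\operatorname{supp}\nu_j$ with
$$
\Bigl||P\cap C|-\sum_j\nu_j(C)\Bigr|\le\sqrt{V\log(4|\mathcal F|)}\qquad\text{for all }C\in\mathcal F.
$$

*Proof.* Draw independent points $X_j\sim\nu_j$. They are almost surely distinct. For each $C$, at most $V$ of the variables $1_C(X_j)$ are non-constant. Apply Hoeffding's inequality and a union bound. ∎

**Reduction to finitely many sets.** Suppose the target measure on $S^d$ has bounded density. Taking centres in a fine net and heights in a fine grid gives a family $\mathcal F$ of $N^{O(1)}$ caps with the following property: every cap $C$ satisfies $C^-\subset C\subset C^+$ for some $C^\pm\in\mathcal F$ whose target measures differ by at most $1/N$.

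The discrepancy over all caps then exceeds the discrepancy over $\mathcal F$ by at most $1$. The same holds for balls of radius at most $R$ that meet a fixed bounded set, using the empty set and balls of radius at most $R+1$. In both cases the error in Lemma 4 is $O(\sqrt{VL})$.

**Lemma 5.** Let $\nu$ be a non-atomic probability measure on $\mathbb R^d$, $d\ge 2$, and let $M\ge2$. Any set of full $\nu$-measure contains an $M$-point set $P$ such that, for all balls $B$,
$$\bigl||P\cap B|-M\nu(B)\bigr|\lesssim M^\alpha\sqrt{\log M}.$$

*Proof.* We use the theorem of [13] (see also [12, Ch. 5]): any $m\ge2$ points in $\mathbb R^d$ can be two-coloured so that in every ball the two colour counts differ by $O(m^\alpha\sqrt{\log m})$.

Some ball contains all the points. So for even $m$ we may recolour $O(m^\alpha\sqrt{\log m})$ points and make the two classes equal in size. Passing to one class then changes the proportion of points in any ball by $O(m^{\alpha-1}\sqrt{\log m})$.

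By the Vapnik–Chervonenkis theorem, for large $q$ some sample of $2^qM$ distinct points from $\nu$ approximates $\nu$ within $1/M$ on all balls. Halve this sample $q$ times. The errors in the proportions sum to $O(M^{\alpha-1}\sqrt{\log M})$. ∎

## 3. Proof of Theorem 2 and Corollary 3

For $a\in C_c^\infty(\mathbb R^d)$ put $\|a\|_*=\int|\hat a(\zeta)|(1+|\zeta|)^{d+2}\,d\zeta$.

**Lemma 6.** Let $B$ be a ball with centre $z$ and radius $r=O(1)$. For $|\xi|\ge1$ and $\omega=\xi/|\xi|$,
$$
|\widehat{a1_B}(\xi)|\lesssim|\xi|^{-\frac{d+1}2}\bigl(|a(z+r\omega)|+|a(z-r\omega)|\bigr)+|\xi|^{-\frac{d+2}2}\|a\|_*.
$$

*Proof.* We have $\widehat{1_B}(\xi)=e(-z\cdot\xi)\,r^{d/2}|\xi|^{-d/2}J_{d/2}(2\pi r|\xi|)$. For all $u>0$,
$$J_{d/2}(u)=\sqrt{2/(\pi u)}\,\cos\bigl(u-(d+1)\pi/4\bigr)+O(1/u).$$
Since $r^{d/2-1}=O(1)$, there are coefficients $c_\pm=c_\pm(r)=O(1)$ with
$$
\widehat{1_B}(\xi)=|\xi|^{-\frac{d+1}2}\sum_\pm c_\pm\, e(-z\cdot\xi\pm r|\xi|)+O\bigl(|\xi|^{-\frac{d+2}2}\bigr)\qquad(\xi\ne0).
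$$
If $|\zeta|\le|\xi|/2$, then $|\xi-\zeta|=|\xi|-\omega\cdot\zeta+O(|\zeta|^2/|\xi|)$. Therefore
$$
\widehat{1_B}(\xi-\zeta)=|\xi|^{-\frac{d+1}2}\sum_\pm c_\pm\, e(-z\cdot\xi\pm r|\xi|)\,e\bigl(\zeta\cdot(z\mp r\omega)\bigr)+O\bigl(|\xi|^{-\frac{d+2}2}(1+|\zeta|)^{d+2}\bigr).
$$
This also holds for $|\zeta|>|\xi|/2$, because the left side and the main term are both $O(1)$. Multiply by $\hat a(\zeta)$, integrate, and use Fourier inversion. ∎

### Proof of Theorem 2

Extend $f$ by zero, and enlarge $R$ so that some ball of radius $R$ contains $\Omega$. Set
$$
n=N^{1/d},\qquad\varepsilon=L^{-1/d},\qquad W=(n/\varepsilon)^{(d-1)/2}=(NL)^\alpha .
$$

**Construction.** Let $Q_j$ run over the closed cubes of the grid of side $L^{-1}$ that lie in $\Omega$. They cover $\Omega$ up to volume $O(1/L)$. Let $Q_j'$ be the concentric cube of side $L^{-1}-L^{-2}$.

Choose smooth functions $0\le a_j\le1$, equal to $1$ on $Q_j'$ and supported in the interior of $Q_j$, whose derivatives of order $m$ are $O_m(L^{2m})$. Then
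$$\sum_ja_j\le1,\qquad\sum_j\|a_j\|_*\le L^{O(1)}.$$

Put $n_j=(N\min_{Q_j}f)^{1/d}\asymp n$. Fix a smooth probability density $\psi$ supported in $\{|x|<1/2\}$. For $p\in n_j^{-1}\mathbb Z^d$ define the bump
$$\psi_{j,p}(x)=(n_j/\varepsilon)^d\,\psi\bigl(n_j(x-p)/\varepsilon\bigr).$$
Poisson summation gives
$$
g_j(x):=\sum_p\psi_{j,p}(x)=n_j^d\sum_{k\in\mathbb Z^d}\hat\psi(\varepsilon k)\,e(n_jk\cdot x).
$$
Define
$$
h=Nf+\sum_ja_j\,(g_j-n_j^d).
$$
By the choice of $n_j$, we have $h\ge\sum_ja_jg_j\ge0$.

**The bias.** Let $B$ have radius at most $R+2$. Apply Lemma 6 to $a_j$ at $\xi=-n_jk$. For fixed $k\neq0$, the two points $z\pm r\omega$ do not depend on $j$. Since $\sum_j a_j\le1$, we get
$$
\Bigl|\int_B(h-Nf)\Bigr|\lesssim n^{d-\frac{d+1}2}\bigl(1+n^{-1/2}L^{O(1)}\bigr)\sum_{k\ne0}\frac{|\hat\psi(\varepsilon k)|}{|k|^{(d+1)/2}}\lesssim W. \tag{2}
$$
The last step uses the rapid decay of $\hat\psi$, which makes the sum $O(\varepsilon^{-(d-1)/2})$. In particular $\int h=N+O(W)$.

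**The main points.** Call $\psi_{j,p}$ *good* if the cube of side $1/n_j$ centred at $p$ lies in $Q_j'$. For each $j$, the number of good bumps lies between $(n_j(L^{-1}-L^{-2})-2)^d$ and $n_j^d\operatorname{vol}(Q_j')$. As $f$ is Lipschitz, their total number $N_1$ satisfies
$$
N/L\le N-N_1\lesssim N/L.
$$

Let $h_1$ be the sum of the good bumps, so that $h_1\le h$. Suppose a ball $B$ of radius at most $R+1$ cuts a good bump. Then that bump is supported in a shell of width $O(\varepsilon/n)$ around $\partial B$. The shell is a difference of two balls, so by (2) the number of such bumps is at most
$$
\int_{\text{shell}}h\lesssim N\varepsilon/n+W\lesssim n^{d-1}\varepsilon .
$$
Let $\mathcal F$ be the finite family of balls from Section 2. Lemma 4 gives $N_1$ points whose count in each $B\in\mathcal F$ is
$$\int_Bh_1+O\bigl(\sqrt{n^{d-1}\varepsilon L}\bigr)=\int_Bh_1+O(W).$$

**The remaining points.** The function $h-h_1$ is nonnegative, vanishes outside $\Omega$, and has integral $N-N_1+O(W)$. Apply Lemma 5 to its normalization, with $M=N-N_1$. This gives $N-N_1$ further points in $\Omega$ whose count in any ball $B$ is
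$$
\int_B(h-h_1)+O\bigl(W+(N/L)^\alpha\sqrt L\bigr).
$$
Here $(N/L)^\alpha\sqrt L=N^\alpha L^{1/(2d)}\le W$, because $d\ge2$.

The union of the two sets has $N$ points. By (2), its discrepancy is $O(W)$ on $\mathcal F$, and hence on all balls of radius at most $R$. ∎

### Proof of Corollary 3

(a) Identify the torus with $\Omega=[0,1)^d$. A ball of radius less than $1/2$ in the torus is a disjoint union of at most $2^d$ sets $B\cap\Omega$, where the $B$ are Euclidean balls of the same radius. Apply Theorem 2.

(b) Use a cubical grid in $\mathbb R^{d+1}$ to partition $S^d$ into finitely many pieces $U_l$ of diameter at most $\tau/2$, and discard the null pieces. Choose $x_l\in U_l$, and project $U_l$ stereographically from $-x_l$. The image of the normalized measure $\sigma|_{U_l}$ satisfies the hypotheses of Theorem 2.

Let $\tau\le|t|<1$; the case $|t|\ge1$ is trivial. Suppose $C(c,t)$ neither contains $U_l$ nor is disjoint from it. Then $|x_l\cdot c-t|\le\tau/2$, and so $|(-x_l)\cdot c-t|\ge\tau$. The boundary of the cap therefore has distance at least $\tau$ from the pole of the projection. Hence the cap projects to a ball of radius $O(1/\tau)$, or to the complement of such a ball.

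Choose integers $N_l=N\sigma(U_l)+O(1)$ with sum $N$. Apply Theorem 2 to each piece with $N_l$ points, and add the errors. The theorem covers both open and closed balls, by taking limits. ∎

## 4. Covering the sphere by thin tubes

The constant in Theorem 2 grows with $R$, because a nearly flat boundary can resonate with the grid. To handle all caps, we replace the grid directions by great circles that never cluster.

For odd $d$, the next lemma follows from the Hopf fibration. Closely related counting estimates for great circles appear in [8, 10], so I do not claim the lemma as new. Here is a short proof for all $d\ge3$.

**Lemma 7.** Let $d\ge3$ and $0<\delta<1$. There is a finite list of two-dimensional linear subspaces $E_j\subset\mathbb R^{d+1}$ such that every $x\in S^d$ satisfies:

1. $\operatorname{dist}(x,E_j)\le\delta$ for some $j$;
2. $\#\{j:\operatorname{dist}(x,E_j)\le K\delta\}\lesssim K^{2d-2}$ for all $K\ge1$.

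*Proof.* Put $k=d-1\ge2$ and $\eta=\sqrt{\delta/k}$. Identify $\mathbb R^{2k}$ with $\mathbb C^k$ by grouping the coordinates in consecutive pairs. Define a real-linear map $T:\mathbb R^{2k}\to\mathbb R^k$ by
$$
(Tu)_l=\eta u_l+\eta^2u_{k+l}\qquad(1\le l\le k).
$$
Let $\Xi$ be the set of $\xi\in\mathbb Z[i]^k$ whose complex coordinates all have modulus at most $3/\eta$. For $\xi\in\Xi$ put
$$
E_\xi=\{(z,T(z\xi)):z\in\mathbb C\}\subset\mathbb C\times\mathbb R^k=\mathbb R^{d+1}.
$$
Note that $|T(z\xi)|\le6\sqrt k\,|z|$.

Fix $z\in\mathbb C$ with $|z|=1$, and fix $y\in\mathbb R^k$. Write $u=z\xi\in\mathbb R^{2k}$. Each coordinate pair of $u$ lies in a rotated copy of $\mathbb Z^2$. Define *targets*
$$
v_l=y_l/\eta,\qquad v_{k+l}=(v_l-u_l)/\eta\qquad(1\le l\le k).
$$
Then
$$
(Tu-y)_l=\eta^2(u_{k+l}-v_{k+l})=\eta(u_l-v_l)+\eta^2u_{k+l}. \tag{3}
$$
Since $k\ge2$, the index $l$ belongs to a strictly earlier pair than $k+l$. So the two targets of each pair are determined by $y$ and the earlier pairs of $u$. This has two consequences.

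*(A) If $|y|\le1$, some $\xi\in\Xi$ satisfies $|T(z\xi)-y|\le\delta$.*

Choose the pairs of $u$ in order, each within distance $1$ of its target pair. Every target then has absolute value at most $1/\eta$. Each pair has length at most $\sqrt2/\eta+1\le3/\eta$, so $\xi\in\Xi$. By (3), $|Tu-y|\le\sqrt k\,\eta^2\le\delta$.

*(B) For any $y$ and any $K\ge1$, at most $O(K^{2k})$ elements $\xi\in\Xi$ satisfy $|T(z\xi)-y|\le K\delta$.*

For such $\xi$, (3) gives $|u_{k+l}-v_{k+l}|\le kK$ and $|u_l-v_l|\le kK+3$. Given the earlier pairs, each pair therefore has $O(K^2)$ possible values.

Now let $x=(x',x'')\in S^d\subset\mathbb C\times\mathbb R^k$. If $|x''|\le|x'|$, apply (A) with $z=x'/|x'|$ and $y=x''/|x'|$. This shows that $x$ is within $\delta$ of some $E_\xi$.

For arbitrary $x\in S^d$, the inequality $\operatorname{dist}(x,E_\xi)\le K\delta$ implies $|x''-T(x'\xi)|\lesssim K\delta$. If $K\delta$ is below a small constant, this forces $|x'|\gtrsim1$. Then (B) bounds the number of such $\xi$ by $O(K^{2k})$. If instead $K\delta\gtrsim1$, use $|\Xi|\lesssim\delta^{-k}\lesssim K^k$.

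Finally, $O(1)$ rotated copies of $\{|x''|\le|x'|\}$ cover $S^d$. The corresponding rotated copies of the family $\{E_\xi\}$ form the required list. ∎

## 5. The bias of one tube

Fix an integer $\lambda\ge100$ and put $\delta=\lambda^{-1/2}$. Call a smooth function on $S^d$ *$\delta$-smooth* if its derivatives of each order $m\ge0$ are $O_m(\delta^{-m})$.

Given a two-dimensional subspace $E$, choose orthonormal coordinates with $E=\operatorname{span}(e_1,e_2)$. Write
$$
x=\bigl(\sqrt{1-|w|^2}\cos\varphi,\ \sqrt{1-|w|^2}\sin\varphi,\ w\bigr),\qquad w\in\mathbb R^{d-1},\ |w|<1.
$$
Then $|w|=\operatorname{dist}(x,E)$, and $d\sigma=\gamma_d\,d\varphi\,dw$ for a constant $\gamma_d$.

Define a measure $\beta_E$ by replacing the integral in $\varphi$ with a Riemann sum:
$$
\int G\,d\beta_E=\gamma_d\,\frac{2\pi}\lambda\sum_{l=0}^{\lambda-1}\int G(2\pi l/\lambda,w)\,dw.
$$
This measure is non-atomic. It lives on $\lambda$ hypersurfaces $\{\varphi=\text{const}\}$, which we call *pages*.

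**Lemma 8.** Let $a$ be $\delta$-smooth and supported in $\{|w|\le4\delta\}$. Let $C=C(c,t)$ be any cap, and put $s=\operatorname{dist}(c,E)$. For every integer $A\ge1$,
$$
\Bigl|\int_Ca\,d\beta_E-\int_Ca\,d\sigma\Bigr|\lesssim_A\delta^{d+1}(1+s/\delta)^{-A}.
$$

*Proof.* For fixed $w$, the set $I_w=\{\varphi:x\in C\}$ is an arc. It may be empty, a point, or the whole circle.

**Case 1: $s\le10\delta$.** Compare the Riemann sum of $a(\cdot,w)$ over $I_w$ with the trapezoidal rule between the first and last nodes in $I_w$. The ends of the arc contribute $O(1/\lambda)$. The trapezoidal error is $O(\lambda^{-2}\sup|\partial_\varphi^2a|)=O(1/\lambda)$. Integrating over $|w|\le4\delta$ gives $O(\delta^{d-1}/\lambda)=O(\delta^{d+1})$.

**Case 2: $s>10\delta$.** We first show that, for every nonzero integer $q$,
$$
\Bigl|\int_Ca\,e^{iq\lambda\varphi}\,d\sigma\Bigr|\lesssim_A\delta^{d+1}|q|^{-1-A}(s/\delta)^{-A}. \tag{4}
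$$
Rotating the coordinates within $E$ and within $E^\perp$ does not change the left side. So we may assume $c=\kappa e_1+se_3$, where $\kappa=\sqrt{1-s^2}$.

Put $u=se_1-\kappa e_3$, and consider the vector field
$$
X(x)=(x\cdot u)\,e_2-x_2\,u.
$$
It generates the rotations of the plane $\operatorname{span}(u,e_2)$, which is orthogonal to $c$. These rotations preserve both $C$ and $\sigma$. Hence
$$
\int_CXG\,d\sigma=0\quad\text{for every smooth }G. \tag{5}
$$
We have $Xx_1=-sx_2$ and $Xx_2=sx_1-\kappa x_3$, so
$$
\vartheta:=X\varphi=\frac{x_1Xx_2-x_2Xx_1}{x_1^2+x_2^2}=s-\frac{\kappa\,x_1x_3}{x_1^2+x_2^2}.
$$
On $\{|w|\le4\delta\}$ the last fraction has absolute value at most $5\delta$. Thus $\vartheta\ge s/2$ there, and the derivatives of $\vartheta$ of each order are bounded. Since $s\ge\delta$, the derivatives of $1/\vartheta$ of order $m$ are $O_m(s^{-1}\delta^{-m})$ on this set.

Consequently, if $b$ is $\delta$-smooth and supported in $\{|w|\le4\delta\}$, then so is $b_1=s\delta\,X(b/\vartheta)$. Applying (5) to $G=(b/\vartheta)e^{iq\lambda\varphi}$ gives
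$$
\int_Cb\,e^{iq\lambda\varphi}\,d\sigma=\frac{i}{q\lambda s\delta}\int_Cb_1\,e^{iq\lambda\varphi}\,d\sigma .
$$
Start from $b=a$ and repeat this $A$ times. As $\lambda\delta=1/\delta$, we gain the factor $(|q|s/\delta)^{-A}$.

For the final amplitude $b$, two ordinary integrations by parts give
$$
\Bigl|\int_{I_w}b\,e^{iq\lambda\varphi}\,d\varphi\Bigr|\lesssim\frac1{|q|\lambda}+\frac{\delta^{-2}}{q^2\lambda^2}\lesssim\frac{\delta^2}{|q|}.
$$
Integrating over $|w|\le4\delta$ proves (4).

Return to the original coordinates, and let $g(\varphi)=\gamma_d\int(a1_C)(\varphi,w)\,dw$. For fixed $\varphi$, the function $w\mapsto x\cdot c$ is real-analytic. It is non-constant, because its gradient at $w=0$ has length $s>0$. Its level sets are therefore null, and $g$ is continuous by dominated convergence.

The continuous function
$$
\theta\longmapsto\frac{2\pi}\lambda\sum_{l=0}^{\lambda-1}g(\theta+2\pi l/\lambda)
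$$
has the Fourier series
$$\sum_{q\in\mathbb Z}e^{iq\lambda\theta}\int_Ca\,e^{-iq\lambda\varphi}\,d\sigma.$$
By (4) the series converges absolutely, so it equals the function everywhere. At $\theta=0$ the function is $\int_Ca\,d\beta_E$. The term $q=0$ is $\int_Ca\,d\sigma$. Summing (4) over $q\ne0$ finishes the proof. ∎

## 6. Proof of Theorem 1

We prove a slightly more general statement.

**Proposition 9.** Let $d\ge3$. Let $F\ge0$ be a smooth function on $S^d$ with $\int F\,d\sigma=1$, whose derivatives of each order $m\ge0$ are $O_m(L^m)$. Then some $N$-point set $P\subset\operatorname{supp}F$ satisfies
$$
\sup_C\Bigl||P\cap C|-N\int_CF\,d\sigma\Bigr|\lesssim N^\alpha L^{\frac12-\frac1{2d^2}}.
$$

*Proof.* Set
$$
\lambda=\bigl\lceil N^{1/d}L^{-(d-1)/d^2}\bigr\rceil,\qquad\delta=\lambda^{-1/2}.
$$
Let $\rho_0$ be a power of $2$ with $\rho_0\asymp N^{-1/d}L^{-1/d^2}$. For large $N$ we have $\rho_0\ge\delta^{d+1}$ and $L\le1/\delta$. Moreover,
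$$
N\delta^{d+1}\asymp N^\alpha L^{\frac12-\frac1{2d^2}},\qquad N\rho_0\asymp\lambda\rho_0^{2-d}\asymp N^{2\alpha}L^{-1/d^2}. \tag{6}
$$

**Step 1: a measure on pages with small bias.** Take the planes $E_j$ from Lemma 7. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,3/2]$ and vanishes on $[2,\infty)$. Put
$$
\chi_j(x)=\chi\Bigl(\frac{\operatorname{dist}(x,E_j)}\delta\Bigr),\qquad
\tilde\chi_j(x)=\chi\Bigl(\frac{\operatorname{dist}(x,E_j)}{2\delta}\Bigr),\qquad
a_j=\frac{F\chi_j}{\sum_l\chi_l}.
$$
By Lemma 7, $\sum_l\chi_l\ge1$, and each point lies in the supports of only $O(1)$ of these functions. Hence $a_j$ and $\tilde\chi_j$ are $\delta$-smooth, uniformly in $j$. Also $\sum_ja_j=F$ and $\sum_j\tilde\chi_j\lesssim1$. Define
$$
\mu_0=\sum_ja_j\,\beta_{E_j},\qquad\tilde\mu=\sum_j\tilde\chi_j\,\beta_{E_j}.
$$

By part 2 of Lemma 7 and a dyadic decomposition, every $c\in S^d$ satisfies
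$$
\sum_j\bigl(1+\operatorname{dist}(c,E_j)/\delta\bigr)^{-(2d-1)}\lesssim1.
$$
So Lemma 8 with $A=2d-1$ gives, for every cap $C$,
$$
\mu_0(C)=\int_CF\,d\sigma+O(\delta^{d+1}),\qquad
\tilde\mu(C)=\int_C\sum_j\tilde\chi_j\,d\sigma+O(\delta^{d+1}).
$$
This includes $C=S^d$. The probability measure $\mu=\mu_0/\mu_0(S^d)$ therefore satisfies
$$
\mu(C)=\int_CF\,d\sigma+O(\delta^{d+1}). \tag{7}
$$
A band $Z=\{x\in S^d:t-b\le x\cdot c<t+b\}$ is a difference of two caps, and $\sigma(Z)\lesssim b$. Thus
$$
\mu(Z)+\tilde\mu(Z)\lesssim b\qquad\text{whenever }b\ge\delta^{d+1}. \tag{8}
$$

**Step 2: few cubes are split by a cap.** Consider the half-open dyadic cubes obtained by repeatedly bisecting $[-2,2)^{d+1}$, down to side $\rho_0$. Say that a cap $C$ *splits* a cube $Q$ if $Q\cap\operatorname{supp}\mu$ meets both $C$ and its complement. We claim that
$$
\#\{\text{cubes of side }\rho\text{ split by }C\}\lesssim\lambda\rho^{2-d}\qquad(\rho_0\le\rho\le4). \tag{9}
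$$

Choose a point $x\in\operatorname{supp}\mu$ in each split cube. The sets $B(x,\rho)\cap S^d$ have bounded overlap, and they all lie in one band of width $O(\rho)$.

Suppose first that $\rho\le\delta$. Each chosen $x$ lies on a page of some $\beta_{E_j}$, with coordinate $|w|\le2\delta$. The points of that page with $|w'-w|\le\rho/2$ lie in $B(x,\rho)$, and $\tilde\chi_j=1$ on them. Hence
$$\tilde\mu(B(x,\rho))\gtrsim\rho^{d-1}/\lambda.$$
Comparing with (8) gives (9).

If $\rho>\delta$, use $\sigma(B(x,\rho))\gtrsim\rho^d$ instead. This bounds the count by $O(\rho^{1-d})$, and $\rho^{1-d}\le\lambda\rho^{2-d}$ in this range. So (9) holds in both cases.

**Step 3: dividing $N\mu$ into unit masses.** Give each cube of side $\rho_0$ the restriction of $N\mu$ to it. Process the cubes from smallest to largest, as follows. If a cube holds a measure of mass $m$, remove $\lfloor m\rfloor$ probability measures proportional to it. Pass the remainder, which has mass less than $1$, to the parent cube.

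The mass arriving at the root is an integer, so nothing is left over. We obtain a decomposition
$$N\mu=\nu_1+\dots+\nu_N$$
into non-atomic probability measures. A cube of side greater than $\rho_0$ receives mass less than $2^{d+1}$, so it produces $O(1)$ of them.

If a cap $C$ cuts $\nu_l$, then it splits the cube that produced $\nu_l$. The split cubes of side $\rho_0$ meet the sphere inside a band of width $O(\rho_0)$. By (8), they produce $O(N\rho_0)$ measures in total. Using (9) for the larger cubes, the number of measures cut by $C$ is at most
$$
V\lesssim N\rho_0+\sum_{\text{dyadic }\rho>\rho_0}\lambda\rho^{2-d}
\lesssim N\rho_0+\lambda\rho_0^{2-d}
\lesssim N^{2\alpha}L^{-1/d^2}.
$$
Here we used $d\ge3$ and (6).

**Step 4: sampling.** Apply Lemma 4 with the finite family of caps from Section 2. By (7) and (6), the resulting $N$-point set has discrepancy
$$
O\bigl(N\delta^{d+1}+\sqrt{VL}+1\bigr)=O\bigl(N^\alpha L^{\frac12-\frac1{2d^2}}\bigr)
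$$
over all caps. ∎

**Proof of Theorem 1.** Part (a) is the case $F=1$.

For (b), choose a smooth function $0\le g\le1$ supported in $[0,1]^d$, with $1-\int g\asymp1/L$ and with derivatives of order $m$ bounded by $O_m(L^m)$. Put $N_1=\lfloor N\int g\rfloor$, so that $\log N_1\asymp L$.

Inverse stereographic projection maps balls to caps. It carries the probability density $g/\int g$ to a density $F$ satisfying the hypotheses of Proposition 9. We obtain $N_1$ points in the cube whose count in every ball $B$ is
$$N\int_Bg+O\bigl(N^\alpha L^{\frac12-\frac1{2d^2}}\bigr).$$

Place the remaining $N-N_1\asymp N/L$ points by Lemma 5, applied to the normalization of $1_{[0,1]^d}-g$. This adds an error $O(N^\alpha L^{1/(2d)})$, which is smaller. ∎

**Remark.** The obstacle to treating all caps on $S^2$ in this way is Lemma 7. It would require covering $S^2$ by arbitrarily thin congruent zones around great circles with bounded multiplicity. I do not know whether such coverings exist.
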